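\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Sp}{\mathsf{S}}
\newcommand{\Ba}{\mathsf{B}}
\newcommand{\Cas}{\mathrm{Cas}}
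\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}

\title{Strong asymptotic freeness of Haar unitaries in representations of nearly exponential dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that independent Haar unitaries of size $n$ are almost surely strongly asymptotically free in every nontrivial irreducible representation of $\U(n)$ given by two partitions of total size at most $n/(\log n)^{13}$, uniformly in the representation. The statement is false for total size $n$.

Magee and de la Salle reached total size $n^{\frac1{42}-\eps}$, and Chen, Garza-Vargas and van Handel reached $n^{\frac13-\eps}$.
\end{abstract}

\tableofcontents

\section{Introduction}

The unitary group $\U(n)$ acts on the tensor space
\[
(\C^n)^{\otimes k}\otimes\big((\C^n)^\vee\big)^{\otimes\ell}.
\]
As in \cite{MdlS}, we write $\pi_{k,\ell}$ for the subrepresentation orthogonal to the invariant vectors. Fix $r\ge2$, and let $x_1,\dots,x_r$ be a basis of the free group $\F_r$, viewed in the reduced $C^*$-algebra. Our main result is as follows.

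\begin{thm}\label{thm:main}
For each $n$, let $U_1^{(n)},\dots,U_r^{(n)}$ be independent and Haar distributed in $\U(n)$. With probability one, every non-commutative $*$-polynomial $p$ satisfies
\[
\sup_{1\le k+\ell\le n/(\log n)^{13}}\Big|\big\|p\big(\pi_{k,\ell}(U_1^{(n)}),\dots,\pi_{k,\ell}(U_r^{(n)})\big)\big\|-\|p(x_1,\dots,x_r)\|\Big|\longrightarrow0 .
\]
\end{thm}

In particular the range $k+\ell\le n^A$ is admissible for every $A<1$. \emph{This exponent is optimal.} Indeed, $\pi_{n,0}$ contains the determinant. If $w_1,w_2$ freely generate a subgroup of $[\F_r,\F_r]$, then $w_1+w_1^{-1}+w_2+w_2^{-1}$ therefore has norm $4$ in $\pi_{n,0}$, while its reduced norm is $2\sqrt3$.

For $\SU(n)$ the result can be phrased in terms of the dimension alone.

\begin{cor}\label{cor:SU}
For each $n$, let $V_1^{(n)},\dots,V_r^{(n)}$ be independent and Haar distributed in $\SU(n)$. With probability one, every non-commutative $*$-polynomial $p$ satisfies
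\[
\sup_{\pi}\Big|\big\|p\big(\pi(V_1^{(n)}),\dots,\pi(V_r^{(n)})\big)\big\|-\|p(x_1,\dots,x_r)\|\Big|\longrightarrow0,
\]
where $\pi$ runs over the nontrivial irreducible representations of $\SU(n)$ of dimension at most $\exp\big(n/(\log n)^{12}\big)$.
\end{cor}

The proof has three ingredients.
\begin{itemize}
\item We regard the random representation of $\F_r$ as one deterministic representation on vector-valued functions on $\U(n)^r$. Using the Casimir operator, we show that Haagerup's inequality \cite{Haa} nearly holds on functions whose Fourier support consists of weights with all entries $o(n)$; see \S\ref{sec:haagerup}. This step alone gives every $A<\frac12$.
\item Periodic words leave this class of functions too soon. We show that words with few repeated subwords stay in it, up to a very small error, for lengths almost linear in $n$; see \S\ref{sec:height}.
\item We show that an outlier eigenvalue is always detected by a polynomial supported on such words; see \S\ref{sec:outliers}.
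\end{itemize}

Strong convergence originates in the work of Haagerup and Thorbj{\o}rnsen \cite{HT}. The case $(k,\ell)=(1,0)$ of Theorem \ref{thm:main} is due to Collins and Male \cite{CM}, and Bordenave and Collins \cite{BC} treated $k+\ell\le c\log n/\log\log n$. Magee and de la Salle \cite{MdlS} obtained the first polynomial range, $A<\frac1{42}$. Chen, Garza-Vargas and van Handel \cite{CGvH} raised this to $A<\frac13$, which is the best earlier result known to us. These last two works rest on the polynomial method of \cite{CGTvH} and on the rationality in $n$ of expected characters. We use neither.

Several ideas below have precedents. Studying a random matrix through its multiplication operator on polynomials of low degree is the approach of Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW} for Gaussian matrices. The path-recording oracle of Ma and Huang \cite{MH} is a related device for Haar unitaries, and approximate Cuntz relations are used to prove strong convergence by Shlyakhtenko \cite{Shl}. It is classical that representations realized on the boundary of $\F_r$ are tempered (see \cite{Kuhn}), and \S\ref{sec:haagerup} is an approximate form of this fact. Combining Haagerup's inequality with high powers is borrowed from \cite[\S6.2]{MdlS}. Exposing a random word along one trajectory, as in \S\ref{sec:traj}, goes back to Broder and Shamir \cite{BS}; compare \cite{AGL} for $\U(n)$.

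We single out the case of the averaging operator.

\begin{cor}\label{cor:hecke}
With probability one, uniformly in $1\le k+\ell\le n/(\log n)^{13}$,
\[
\Big\|\sum_{j=1}^r\pi_{k,\ell}(U_j^{(n)})+\pi_{k,\ell}(U_j^{(n)})^{-1}\Big\|=2\sqrt{2r-1}+o(1).
\]
\end{cor}

Gamburd, Jakobson and Sarnak \cite{GJS} ask for a gap over all representations at once, with $n$ fixed. Our results do not address that question. We also do not know whether the logarithms, which we have not optimized, can be removed.

All of the above follows from a tail bound for a single representation. Let $\lambda$ be the left regular representation of $\F_r$, and let $\pi_\Lambda$ be the irreducible representation of $\U(n)$ of highest weight $\Lambda\in\Z^n$.

\begin{thm}\label{thm:tail}
For every $a\in\C[\F_r]$ and $\eps>0$ there is $c>0$ such that, for all large $n$ and all $\Lambda$ with $1\le\sum_i|\Lambda_i|\le cn/(\log n)^{11}$,
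\[
\prob\Big(\big\|a\big(\pi_\Lambda(U_1^{(n)}),\dots,\pi_\Lambda(U_r^{(n)})\big)\big\|>\|\lambda(a)\|+\eps\Big)\le\dim(\pi_\Lambda)\exp\Big(-\frac{cn}{(\log n)^{11}}\Big).
\]
\end{thm}

\section{Preliminaries}

Inner products are antilinear in the first variable.

\subsection{Representation theory of $\U(n)$}

The facts recalled here can be found in \cite{GW}. Highest weights are the non-increasing sequences $\Lambda\in\Z^n$. For a representation $T$, let $dT$ be its derivative, extended complex linearly to $M_n(\C)$.

Put $K=\|\Lambda\|_1=\sum_i|\Lambda_i|$. Then $\pi_\Lambda$ occurs in a tensor space with $k+\ell=K$. So it extends holomorphically to $\mathrm{GL}_n(\C)$, and
\begin{equation}\label{eq:basic}
\dim\pi_\Lambda\le n^K,\qquad\|\pi_\Lambda(h)\|\le\max(\|h\|,\|h^{-1}\|)^K,\qquad\|d\pi_\Lambda(H)\|\le K\|H\|.
\end{equation}
Conversely, each irreducible component of $\pi_{k,\ell}$ satisfies $1\le\|\Lambda\|_1\le k+\ell$.

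The weights of $\pi_\Lambda$ lie in the convex hull of the permutations of $\Lambda$. Every highest weight in $\pi_\Lambda\otimes\pi_\nu$ has the form $\nu+\omega$ with $\omega$ a weight of $\pi_\Lambda$. We define the \emph{height} of a finite-dimensional representation as the largest value of $\|\omega\|_\infty$ among its weights. Thus $\pi_\nu$ and its dual have height $\|\nu\|_\infty$. Height is subadditive for tensor products, and more generally for products of commuting representations.

The Casimir operator $\Cas(T)=\sum_{i,j}dT(E_{ij})\,dT(E_{ji})$ acts in $\pi_\nu$, and in its dual, by the scalar
\[
c(\nu)=\langle\nu,\nu+2\varrho\rangle,\qquad2\varrho=(n-1,n-3,\dots,1-n).
\]
Given $\Lambda$, set
\[
\Omega(T)=\sum_{i,j}d\pi_\Lambda(E_{ij})\otimes dT(E_{ji})=\tfrac12\big(\Cas(\pi_\Lambda\otimes T)-1\otimes\Cas(T)-c(\Lambda)\big).
\]

\begin{lem}\label{lem:omega}
Suppose that $1\le K\le n/4$ and that $T$ has height at most $M$. Then $c(\Lambda)\ge Kn/2$, and
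\[
-\frac{2M}n\le-\frac{\Omega(T)}{c(\Lambda)}\le1+\frac{2M}n .
\]
\end{lem}

\begin{proof}
Positive entries of $\Lambda$ are among the first $K$ and negative entries among the last $K$. Hence $c(\Lambda)\ge K(n-2K)\ge Kn/2$.

The eigenvalues of $\Omega(T)$ have the form
\[
\tfrac12\big(c(\nu+\omega)-c(\nu)-c(\Lambda)\big)=\langle\nu,\omega\rangle+\tfrac12\big(c(\omega)-c(\Lambda)\big),
\]
with $\|\nu\|_\infty\le M$ and $\omega$ a weight of $\pi_\Lambda$. We have $\|\omega\|_1\le K$, $\|\omega\|_2\le\|\Lambda\|_2$ and $|\langle\omega,\varrho\rangle|\le\langle\Lambda,\varrho\rangle$. So $|\langle\nu,\omega\rangle|\le KM$ and $|c(\omega)|\le c(\Lambda)$. The eigenvalues therefore lie in $[-c(\Lambda)-KM,\,KM]$.
\end{proof}

\subsection{Functions on $\U(n)^r$}

Let $S=\{x_1^{\pm1},\dots,x_r^{\pm1}\}$. We identify elements of $\F_r$ with reduced words, and write $\Sp_R$ and $\Ba_R$ for the sphere and the ball of radius $R$. For $U\in\U(n)^r$ and $g\in\F_r$, let $g(U)\in\U(n)$ be the value of the word $g$ at $U$.

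Fix $\pi=\pi_\Lambda$, acting on a space $V$, and keep the notation $K=\|\Lambda\|_1$. The random representation of interest is $\rho_U(g)=\pi(g(U))$. Let
\[
\cH=V\otimes L^2(\U(n)^r),\qquad(\rho(g)f)(U)=\rho_U(g)f(U).
\]
This is a unitary representation of $\F_r$. We view $V\subset\cH$ as the constant functions. Summing over an orthonormal basis of $V$ gives, for $y\in\C[\F_r]$,
\begin{equation}\label{eq:HS}
\E\|\rho_U(y)\|^2\le\dim(\pi)\max_{v\in V,\ \|v\|=1}\|\rho(y)v\|^2 .
\end{equation}

For $s\in S$, let $T^s$ be the representation of $\U(n)$ on $L^2(\U(n)^r)$ in which $h$ substitutes $h^{-1}s(U)$ for $s(U)$ and leaves the other generators alone. So $T^{x_j}$ and $T^{x_j^{-1}}$ are the left and right translations in the $j$th variable. The $2r$ representations $T^s$ commute.

Let $\Pi_M^j$ be the projection of $\cH$ onto the sum of the isotypic components of $T^{x_j}$ of height at most $M$. Put $\Pi_M=\Pi_M^1\cdots\Pi_M^r$ and $\cH_M=\Pi_M\cH$. By the Peter--Weyl theorem, $\cH_M$ is finite-dimensional, every $T^s$ has height at most $M$ on it, and $\Cas(T^s)=\Cas(T^{s^{-1}})$ on it. Subadditivity of height gives
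\begin{equation}\label{eq:filtration}
V\subset\cH_0,\qquad\rho(g)\cH_M\subset\cH_{M+K|g|}.
\end{equation}

\section{The height of word maps}\label{sec:height}

By \eqref{eq:filtration}, $\rho(g)v$ has height at most $K|g|$. The main probabilistic input of the paper improves this bound for words that do not repeat themselves too often.

\begin{defn}
A reduced word is \emph{$D$-scattered} if no word of length $D$ occurs in it, as a block of consecutive letters, at more than $D^2$ positions.
\end{defn}

\begin{thm}\label{thm:height}
Let $0<\delta<1$ and $Q\ge1$. There is $\kappa\in(0,1)$ such that the following holds for all large $n$, with
\[
L=\big\lfloor\kappa n/(\log n)^{11}\big\rfloor .
\]
Suppose that $K\le\kappa L$, that $\log n\le D\le Q\log n$, and that $g$ is $D$-scattered with $|g|\le L$. Then for every unit vector $v\in V$,
\[
\|(1-\Pi_{\delta n})\rho(g)v\|\le e^{-QL}.
\]
\end{thm}

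Here $KL$ may be nearly as large as $n^2$. The proof is postponed to \S\ref{sec:traj}--\ref{sec:proofheight}. In \S\ref{sec:haagerup}--\ref{sec:SU} we deduce the results of the introduction from it.

\section{Haagerup's inequality in low height}\label{sec:haagerup}

Assume in this section that $1\le K\le n/4$. For $s\in S$ define
\[
A_s=-\Omega(T^s)/c(\Lambda).
\]
This is a symmetric operator on $\bigcup_M\cH_M$, and it preserves each $\cH_M$. The next lemma says that the $A_s$ behave like the projections of $\ell^2(\F_r)$ onto the words beginning with $s$.

\begin{lem}\label{lem:A}
\begin{enumerate}
\item For every $s\in S$ we have $A_s+\rho(s)A_{s^{-1}}\rho(s)^{-1}=1$.
\item On $\cH_M$ we have $A_s\ge-2M/n$ and $\sum_{s\in S}A_s\le1+4rM/n$.
\end{enumerate}
\end{lem}

\begin{proof}
The definitions give $\pi(h)\otimes T^s(h)=\rho(s)(1\otimes T^s(h))\rho(s)^{-1}$ for $h\in\U(n)$. Let $\mathcal L=1\otimes\Cas(T^s)=1\otimes\Cas(T^{s^{-1}})$. Passing to Casimir operators, first for $s$ and then for $s^{-1}$, we get
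\[
\rho(s)\mathcal L\rho(s)^{-1}-\mathcal L=c(\Lambda)(1-2A_s),\qquad
\rho(s)^{-1}\mathcal L\rho(s)-\mathcal L=c(\Lambda)(1-2A_{s^{-1}}).
\]
Conjugating the second identity by $\rho(s)$ and adding the first proves Part 1.

For Part 2, apply Lemma \ref{lem:omega} to $T^s$ and to $T=\prod_sT^s$. The latter has height at most $2rM$ on $\cH_M$, and $\Omega(T)=\sum_s\Omega(T^s)$.
\end{proof}

\begin{prop}\label{prop:haagerup}
For every $R$ there is a constant $C_R$, depending only on $R$ and $r$, such that for all $M$ and all unit vectors $\xi,\xi'\in\cH_M$,
\[
\Big(\sum_{g\in\Sp_R}|\langle\xi',\rho(g)\xi\rangle|^2\Big)^{\frac12}\le(R+1)\Big(1+C_R\frac{M+K}n\Big).
\]
\end{prop}

\begin{proof}
We may assume $R\ge1$. Put $A_\emptyset=1$ for the empty word. For a reduced word $g=hs$ with last letter $s$, put
\begin{equation}\label{eq:Ag}
A_g=\rho(h)A_s\rho(h)^{-1}=1-\rho(g)A_{s^{-1}}\rho(g)^{-1},
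\end{equation}
where the second equality is Lemma \ref{lem:A}(1).

Let $\gamma=4r(M+2RK)/n$. The inequalities below are between quadratic forms on $\cH_{M+RK}$. By \eqref{eq:filtration} and Lemma \ref{lem:A}(2), the bounds $A_s\ge-\gamma$ and $\sum_sA_s\le1+\gamma$ hold there even after conjugation by $\rho(h)$ with $|h|\le R$. So $A_g\ge-\gamma$ for $|g|\le R$. Moreover, for $|g|<R$, the sum of $A_{gt}$ over the reduced one-letter extensions $gt$ is at most $A_g+\gamma$, by \eqref{eq:Ag}. By induction,
\begin{equation}\label{eq:sphere}
\sum_{g\in\Sp_i}A_g\le1+|\Ba_R|\gamma\qquad(0\le i\le R).
\end{equation}

Fix $g=s_1\cdots s_R\in\Sp_R$. For $0\le i\le R$ let $g_i=s_1\cdots s_i$, $h_i=g^{-1}g_i$, and
\[
W_i=\rho(g_i)\big(1-A_{s_i^{-1}}-A_{s_{i+1}}\big)\rho(g_i)^{-1},
\]
omitting the undefined term when $i=0$ or $i=R$. By \eqref{eq:Ag}, $W_i=A_{g_i}-A_{g_{i+1}}$ for $i<R$, and $W_R=A_g$. Hence $\sum_iW_i=1$. Since $s_i^{-1}\ne s_{i+1}$, we have $W_i\ge-2r\gamma$. Bounding one of the two subtracted terms below by $-\gamma$ and using \eqref{eq:Ag}, we also have
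\[
W_i\le A_{g_i}+\gamma,\qquad\rho(g)^{-1}W_i\rho(g)\le A_{h_i}+\gamma .
\]
The Cauchy--Schwarz inequality for the nonnegative form $W_i+2r\gamma$ now gives
\[
|\langle\xi',(W_i+2r\gamma)\rho(g)\xi\rangle|^2\le\big(\langle\xi',A_{g_i}\xi'\rangle+(2r+1)\gamma\big)\big(\langle\xi,A_{h_i}\xi\rangle+(2r+1)\gamma\big).
\]
The map $g\mapsto(g_i,h_i)$ is injective from $\Sp_R$ to $\Sp_i\times\Sp_{R-i}$, and both factors on the right are nonnegative on the whole of these spheres. So by \eqref{eq:sphere}, the sum of the left side over $g$ is at most $(1+(2r+2)|\Ba_R|\gamma)^2$. Finally, $\sum_i(W_i+2r\gamma)$ is a scalar which is at least $1$, and the triangle inequality in $\ell^2(\Sp_R)$ concludes the proof.
\end{proof}

\begin{cor}\label{cor:low}
Let $a=a^*\in\C[\F_r]$ with $\|\lambda(a)\|=1$, and let $\eps>0$. There is $\delta\in(0,\frac14)$ such that $\|\rho(a)\Pi_{2\delta n}\|\le1+\eps/4$ whenever $1\le K\le\delta n$.
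\end{cor}

\begin{proof}
Let $a$ be supported in $\Ba_q$, and choose $j$ with $2(2jq+1)^2\le(1+\eps/4)^{2j}$. Take $\delta$ so small that $3\delta C_R\le1$ for all $R\le2jq$. We have $\|a^{2j}\|_2\le\|\lambda(a)\|^{2j}=1$. For a unit vector $\xi\in\cH_{2\delta n}$, Jensen's inequality and Proposition \ref{prop:haagerup} give
\[
\|\rho(a)\xi\|^{2j}\le\langle\xi,\rho(a^{2j})\xi\rangle\le\sum_{R=0}^{2jq}2(R+1)\le2(2jq+1)^2.\qedhere
\]
\end{proof}

\begin{rem}
By \eqref{eq:filtration}, the corollary can be applied about $n/K$ times in succession, starting from a constant function. In view of \eqref{eq:HS}, this excludes outliers when $K\log n=o(n/K)$, which covers all $A<\frac12$.
\end{rem}

\section{Detecting outliers with scattered words}\label{sec:outliers}

In this section $a=a^*\in\C[\F_r]$ is supported in $\Ba_q$ with $q\ge1$ and satisfies $\|\lambda(a)\|=1$. In particular $\|a^j\|_2\le1$ for all $j$. We will modify a high power of $a$ so that it is supported on scattered words, while hardly changing it in any representation where $a$ has norm bounded away from $1$ from above. The pointwise product of functions on $\F_r$ is denoted by $\odot$.

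\subsection{Limiting cancellation}

Let $d,N\ge1$ be integers and let $\sigma\colon\Sp_d\to\{\pm1\}$. Set $f(g)=\sigma(u)$ if $g$ begins with $u\in\Sp_d$, and $f(g)=0$ if $|g|<d$. Let $\check f(g)=f(g^{-1})$, and define
\[
b=\mathbf 1_{|g|\ge3d}\odot(1+f)\odot(1-\check f)\odot a^N .
\]
Then $b$ is supported in $\Ba_{qN}$, and $\|b\|_2\le4$. The \emph{core} of a word of length at least $3d$ is obtained by deleting its first $d$ and last $d$ letters. Let $b_\alpha$ be the restriction of $b$ to the words with core $\alpha$.

\begin{lem}\label{lem:scattered}
If $w_1,\dots,w_t$ lie in the support of $b$ and have distinct cores, then $w_t\cdots w_1$ is $2qN$-scattered.
\end{lem}

\begin{proof}
We have $f(w_i)=1$ and $f(w_{i+1}^{-1})=-1$, so fewer than $d$ pairs of letters cancel in $w_{i+1}w_i$. The reduced form of the product is thus a concatenation of pieces of length at most $qN$, the $i$th of which contains the core of $w_i$.

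Any window of $D=2qN$ consecutive letters contains a whole piece, and hence a core. Suppose we know the word in the window, and the positions within the window where that core starts and ends. Then we know the core, hence $i$, hence the location of the window. There are at most $D^2$ pairs of positions.
\end{proof}

\begin{lem}\label{lem:flux}
There is $C_0$, depending only on $a$ and $r$, with the following properties.
\begin{enumerate}
\item We can write
\[
b=\sum_{i,j\ge0,\ i+j\le N}c_i\,a^{N-i-j}\,c_j'+z,
\]
where $c_0=c_0'=1$ and $c_j'=-c_j^*$ for $j\ge1$. Each $c_j$ is supported in $\Ba_{d+q}$, and $\|c_j\|_1\le e^{C_0d}$, $\|z\|_1\le Ne^{C_0d}$.
\item For $j\ge1$ we have $c_j=\sum_{u\in\Sp_d}\sigma(u)c_{j,u}$, where the $c_{j,u}$ do not depend on $\sigma$ and $\sum_u\|c_{j,u}\|_1^2\le C_0$. If $1\le j<d/q$, then $c_j=0$.
\item We have $\sum_\alpha\|b_\alpha\|_1^2\le e^{2C_0d}$.
\end{enumerate}
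\end{lem}

\begin{proof}
For $j\ge1$ put $c_j=f\odot a^j-(f\odot a^{j-1})a$. This vanishes if $qj<d$. Let $\mathbf 1_u$ be the indicator of the words beginning with $u$. Then $c_j=\sum_u\sigma(u)c_{j,u}$ with
\[
c_{j,u}=\sum_{h,g}a^{j-1}(h)\,a(g)\,\big(\mathbf 1_u(hg)-\mathbf 1_u(h)\big)\,hg .
\]
In a nonzero term, the geodesic from $h$ to $hg$ passes through $u$, so $h,hg\in u\Ba_q$. Hence $c_{j,u}$ is supported in $\Ba_{d+q}$, and
\[
\|c_{j,u}\|_1^2\le\|a\|_1^2\,|\Ba_q|\sum_{h\in u\Ba_q}|a^{j-1}(h)|^2 .
\]
Each $h$ lies in at most $|\Ba_q|$ of the sets $u\Ba_q$. This proves Part 2, and the bound on $\|c_j\|_1$ follows by Cauchy--Schwarz.

Telescoping, and then taking adjoints, gives for every $N'\ge0$
\begin{equation}\label{eq:telescope}
(1+f)\odot a^{N'}=\sum_{i=0}^{N'}c_ia^{N'-i},\qquad(1-\check f)\odot a^{N'}=\sum_{j=0}^{N'}a^{N'-j}c_j' .
\end{equation}
If $|g|\le d+q$ and $|h|\ge2d+q$, then $\check f(gh)=\check f(h)$. Since all coefficients of $a^{N-i}$ have modulus at most $1$, it follows that
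\[
\big\|\check f\odot(c_ia^{N-i})-c_i(\check f\odot a^{N-i})\big\|_1\le2\|c_i\|_1|\Ba_{2d+q}|.
\]
Multiply the first identity in \eqref{eq:telescope}, with $N'=N$, pointwise by $1-\check f$. Move this factor past each $c_i$ using the last bound, and apply the second identity. Deleting the words shorter than $3d$ adds an error of $\ell^1$ norm at most $4|\Ba_{3d}|$. This proves Part 1.

At most $|\Sp_d|^2$ words share a core, so $\sum_\alpha\|b_\alpha\|_1^2\le|\Sp_d|^2\|b\|_2^2$. This gives Part 3.
\end{proof}

\subsection{Removing repetitions}

\begin{lem}\label{lem:distinct}
Let $(Y_\alpha)$ be a finite family of operators with sum $Y$. Suppose that $\|Y\|\le\beta$ and $\sum_\alpha\|Y_\alpha\|^2\le(\beta/4m)^2$. Then
\[
\Big\|\sum_{\alpha_1,\dots,\alpha_m\ \mathrm{distinct}}Y_{\alpha_m}\cdots Y_{\alpha_1}-Y^m\Big\|\le\frac{\beta^m}{12}.
\]
\end{lem}

\begin{proof}
The indicator that the $\alpha_i$ are distinct equals
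\[
\det(\mathbf 1_{\alpha_i=\alpha_j})_{i,j}=\sum_{\varsigma}\mathrm{sgn}(\varsigma)\,\mathbf 1\{\alpha_{\varsigma(i)}=\alpha_i\text{ for all }i\},
\]
where $\varsigma$ runs over the permutations of $\{1,\dots,m\}$. The identity contributes $Y^m$.

Let $\varsigma$ move exactly $j\ge2$ points. Summing first over the indices at its fixed points produces $m-j$ factors $Y$. To the remaining sums we apply the triangle inequality. A cycle of length $l\ge2$ costs $\sum_\alpha\|Y_\alpha\|^l\le(\beta/4m)^l$, so $\varsigma$ contributes at most $\beta^m(4m)^{-j}$. There are at most $m^j$ such permutations, and $\sum_{j\ge2}4^{-j}=\frac1{12}$.
\end{proof}

Now fix $0<\eps<1$. Set $d=\lceil C_1\log n\rceil$ and $N=\lceil C_2\log n\rceil$. We choose first $C_1$ and then $C_2\ge1$, depending only on $a,r,\eps$, so that for all large $n$
\begin{equation}\label{eq:choice}
\sqrt{4nC_0}\sum_{j\ge d/q}(1+\eps)^{-j}\le\frac1{2n^2},\qquad n^3e^{2C_0d}\le\Big(\frac{1+\eps/2}{1+\eps/4}\Big)^N .
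\end{equation}
For $1\le m\le n$ define
\begin{equation}\label{eq:y}
y_\sigma=\sum_{\alpha_1,\dots,\alpha_m\ \mathrm{distinct}}b_{\alpha_m}\cdots b_{\alpha_1}\in\C[\F_r].
\end{equation}

\begin{prop}\label{prop:detect}
The following holds for large $n$. Let $\rho_0$ be a unitary representation of $\F_r$ of dimension at most $e^n$, and suppose that $\theta=\|\rho_0(a)\|\ge1+\eps$. Then $\|\rho_0(y_\sigma)\|\ge\frac12\theta^{Nm}$ for at least half of the functions $\sigma$.
\end{prop}

\begin{proof}
Take $\sigma$ uniformly at random. We use the matrix Khintchine inequality \cite[Theorem 4.1.1]{Tro} in the following form: for fixed $p\times p$ matrices $Y_u$,
\[
\E\Big\|\sum_u\sigma(u)Y_u\Big\|\le\Big(2\log(2p)\sum_u\|Y_u\|^2\Big)^{\frac12}.
\]
Put $\zeta=\sum_{j=1}^N\theta^{-j}\|\rho_0(c_j)\|$. Lemma \ref{lem:flux}(2) and \eqref{eq:choice} give $\E\zeta\le\frac12n^{-2}$. So $\zeta\le n^{-2}$ for at least half of the $\sigma$. For such $\sigma$, Lemma \ref{lem:flux}(1) and \eqref{eq:choice} give
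\[
\|\rho_0(b)-\rho_0(a)^N\|\le(2\zeta+\zeta^2)\theta^N+Ne^{C_0d}\le4n^{-2}\theta^N .
\]
Let $\beta=(1+4n^{-2})\theta^N$. Then $\|\rho_0(b)\|\le\beta$ and $\|\rho_0(b)^m-\rho_0(a)^{Nm}\|\le\beta^m-\theta^{Nm}$.

By Lemma \ref{lem:flux}(3) and \eqref{eq:choice}, Lemma \ref{lem:distinct} applies to the operators $\rho_0(b_\alpha)$. It yields $\|\rho_0(y_\sigma)-\rho_0(b)^m\|\le\beta^m/12$. Since $m\le n$, we have $\beta^m=(1+o(1))\theta^{Nm}$. Since $a$ is self-adjoint, $\|\rho_0(a)^{Nm}\|=\theta^{Nm}$. The proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main} from Theorem \ref{thm:height}}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Replace $a\ne0$ by $a^*a/\|\lambda(a)\|^2$ and adjust $\eps$. It then suffices to bound $\prob(\|\rho_U(a)\|\ge1+\eps)$ for $a$ and $\eps$ as in \S\ref{sec:outliers}.

Take $\delta$ from Corollary \ref{cor:low}, and $d,N$ as in \eqref{eq:choice}. Choose
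\[
Q\ge\max\big(2q(C_2+1),\,1+\log(2r+1)\big).
\]
Let $\kappa$ and $L$ be given by Theorem \ref{thm:height} for this $\delta$ and $Q$. Suppose that $1\le K\le\kappa L$ and that $n$ is large. Put $m=\lfloor L/(qN)\rfloor$ and $\Pi=\Pi_{\delta n}$. We claim that for every $\sigma$ and every unit vector $v\in V$,
\begin{equation}\label{eq:claim}
\|\rho(y_\sigma)v\|\le3(1+\eps/2)^{Nm}.
\end{equation}

\emph{The truncated sum.} Expand $\rho(b)\Pi$ by Lemma \ref{lem:flux}(1). We have $K(d+q+qN)\le\delta n$. So by \eqref{eq:filtration}, each factor $\rho(a)$ in the expansion acts on a vector of $\cH_{2\delta n}$. Corollary \ref{cor:low} and \eqref{eq:choice} give
\[
\|\rho(b)\Pi\|\le(N+1)^2e^{2C_0d}(1+\eps/4)^N+Ne^{C_0d}\le(1+\eps/2)^N .
\]
Put $Y_\alpha=\Pi\rho(b_\alpha)\Pi$. By Lemma \ref{lem:flux}(3) and \eqref{eq:choice}, Lemma \ref{lem:distinct} applies with $\beta=(1+\eps/2)^N$. Therefore
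\[
\widetilde Y=\sum_{\alpha_1,\dots,\alpha_m\ \mathrm{distinct}}Y_{\alpha_m}\cdots Y_{\alpha_1}\qquad\text{satisfies}\qquad\|\widetilde Y\|\le2(1+\eps/2)^{Nm}.
\]

\emph{The truncation error.} Let $w_1,\dots,w_m$ be words in the support of $b$ with distinct cores. Each $w_t\cdots w_1$ has length at most $L$, and it is $2qN$-scattered by Lemma \ref{lem:scattered}. Since $\log n\le2qN\le Q\log n$, Theorem \ref{thm:height} applies to all these words. Inserting the projections one at a time,
\[
\big\|\rho(w_m\cdots w_1)v-\Pi\rho(w_m)\cdots\Pi\rho(w_1)v\big\|\le\sum_{t=1}^m\|(1-\Pi)\rho(w_t\cdots w_1)v\|\le me^{-QL}.
\]
We also have $\|b\|_1\le4|\Ba_{qN}|^{1/2}\le(2r+1)^{qN}$. Summing over the words, we obtain
\[
\|\rho(y_\sigma)v-\widetilde Yv\|\le(2r+1)^L\,me^{-QL}\le me^{-L}\le1 .
\]
This proves \eqref{eq:claim}.

\emph{Conclusion.} Choose $\sigma$ uniformly and independently of $U$. By \eqref{eq:basic}, $\dim\pi\le e^n$. Proposition \ref{prop:detect} for each fixed $U$, and \eqref{eq:HS} and \eqref{eq:claim} for each fixed $\sigma$, give
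\[
\tfrac18(1+\eps)^{2Nm}\,\prob\big(\|\rho_U(a)\|\ge1+\eps\big)\le\E_{U,\sigma}\|\rho_U(y_\sigma)\|^2\le9\dim(\pi)(1+\eps/2)^{2Nm}.
\]
As $2Nm\ge L/q$, the theorem follows with $c$ small enough.
\end{proof}

Let $\mathcal F_n$ be the set of highest weights $\Lambda\ne0$ such that
\[
\|\Lambda\|_1\le n/(\log n)^{23/2}\qquad\text{and}\qquad\dim\pi_\Lambda\le\exp\big(n/(\log n)^{12}\big).
\]
Write $\rho_{n,\Lambda}(g)=\pi_\Lambda\big(g(U_1^{(n)},\dots,U_r^{(n)})\big)$.

\begin{prop}\label{prop:uniform}
With probability one, for every $a\in\C[\F_r]$,
\[
\sup_{\Lambda\in\mathcal F_n}\big|\|\rho_{n,\Lambda}(a)\|-\|\lambda(a)\|\big|\longrightarrow0 .
\]
\end{prop}

\begin{proof}
There are at most $2^K$ partitions of size at most $K$, and so at most $4^K$ highest weights with $\|\Lambda\|_1\le K$. Hence the bounds of Theorem \ref{thm:tail} are summable over $\Lambda\in\mathcal F_n$ and over large $n$. By the Borel--Cantelli lemma, almost surely
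\begin{equation}\label{eq:upper}
\limsup_n\sup_{\Lambda\in\mathcal F_n}\|\rho_{n,\Lambda}(a)\|\le\|\lambda(a)\|
\end{equation}
for all $a$ with coefficients in $\mathbb Q+\ii\mathbb Q$. This extends to all $a$ because every norm involved is dominated by $\|\cdot\|_1$.

The lower bound follows by a standard argument. Assume \eqref{eq:upper}, pick any $\Lambda_n\in\mathcal F_n$, and take a free ultrafilter. The limit of $\|\rho_{n,\Lambda_n}(\cdot)\|$ along it is a nonzero $C^*$-seminorm dominated by $\|\lambda(\cdot)\|$. The reduced $C^*$-algebra of $\F_r$ is simple \cite{Pow}, so the two are equal. As the $\Lambda_n$ and the ultrafilter were arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:hecke}]
If $1\le k+\ell\le n/(\log n)^{13}$, then by \eqref{eq:basic} all irreducible components of $\pi_{k,\ell}$ have highest weight in $\mathcal F_n$. So the theorem follows from Proposition \ref{prop:uniform}. The corollary is the case of $\sum_j(x_j+x_j^{-1})$, whose reduced norm is $2\sqrt{2r-1}$ by Kesten's theorem.
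\end{proof}

\section{Proof of Corollary \ref{cor:SU}}\label{sec:SU}

By \cite[Proposition 2.1]{MdlS}, there is an absolute constant $c_0>0$ such that every irreducible representation $\pi$ of $\SU(n)$ is the restriction of some $\pi_\Lambda$ with
\[
\dim\pi\ge\exp\big(c_0\min(\|\Lambda\|_1,n)\big).
\]
For large $n$, every representation in the corollary therefore comes from some $\Lambda\in\mathcal F_n$.

Multiply the $V_j^{(n)}$ by independent uniform scalars $z_j$ of modulus one. The resulting matrices $U_j^{(n)}$ are independent and Haar distributed in $\U(n)$. Since $\pi_\Lambda(z_j)$ is a scalar, the value of $a$ at the matrices $\pi_\Lambda(V_j^{(n)})$ is $\rho_{n,\Lambda}(\chi\odot a)$ for some unitary character $\chi$ of $\F_r$.

As $\chi$ ranges over all unitary characters, the elements $\chi\odot a$ form a compact set for $\|\cdot\|_1$, and all of them have reduced norm $\|\lambda(a)\|$. The convergence in Proposition \ref{prop:uniform} is uniform on this set, because the norms are $1$-Lipschitz for $\|\cdot\|_1$. This proves the corollary.\qed

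\section{Trajectories of scattered words}\label{sec:traj}

In this section $g=s_L\cdots s_1$ is a $D$-scattered reduced word, where now $L$ is any integer with $2\le L+1\le n/2$. Let $g_t=s_t\cdots s_1$ for $0\le t\le L$, and set
\[
\tau=2\log n,\qquad\beta=\frac1{192D^2\tau},\qquad\eta=\frac\beta{8D^2}.
\]
Matrices are indexed by $\{0,\dots,L\}$. We need three standard facts.

First, deleting the entries $(v,t)$ of a matrix at which a given labelling of the rows disagrees with a given labelling of the columns does not increase the operator norm. We call such an operation a \emph{mask}. The map $\cU$ that keeps only the entries with $v<t$ is a sum of $\lceil\log_2(L+1)\rceil$ masks, one for each possible leading binary digit at which $v$ and $t$ differ. Hence $\|\cU\|\le\tau$.

Second, the unit sphere of $\C^{L+1}$ has a $\frac14$-net $\mathcal N$ with $|\mathcal N|\le9^{2(L+1)}$. We have $\|X\|\le2\max_{\alpha,\alpha'\in\mathcal N}\mathrm{Re}\langle\alpha,X\alpha'\rangle$ for every $X$, and $\|X\|\le2\max_{\alpha\in\mathcal N}|\langle\alpha,X\alpha\rangle|$ for Hermitian $X$; see \cite[Chapter 4]{Ver}.

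Third, if $\psi$ is uniform on the unit sphere of $\R^p$, then $\E e^{\langle y,\psi\rangle}\le e^{\|y\|^2/2p}$, as one sees by comparing even moments with those of a Gaussian.

\begin{prop}\label{prop:gram}
Let $\phi\in\C^n$ be a fixed unit vector, and let $\Gamma$ be the Gram matrix of the vectors $\phi_t=g_t(U)\phi$, $0\le t\le L$. Then
\[
\prob\big(\|\Gamma-1\|>2\beta\big)\le9^{4(L+1)}e^{-n\eta^2/16}.
\]
\end{prop}

\begin{proof}
Let $\Delta=\cU(\Gamma)$, so that $\Gamma=1+\Delta+\Delta^*$. Let $\Delta^{[t]}$ be the restriction of $\Delta$ to the indices at most $t$. We will show that $\|\Delta\|\le\beta$ outside an event of the stated probability.

\emph{Step 1: exposing the trajectory.} For $1\le t\le L$ define
\[
J_t=\{0\le v<t:\ s_v=s_t\ \text{ or }\ s_{v+1}=s_t^{-1}\},\qquad\mathcal E_t=\mathrm{span}\{\phi_v:v\in J_t\}.
\]
Conditions involving an undefined letter are taken to be false. The two conditions in $J_t$ exclude each other because $g$ is reduced.

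Given $\phi_0,\dots,\phi_{t-1}$, the tuple $U$ is uniformly distributed among those satisfying $s_v(U)\phi_{v-1}=\phi_v$ for $1\le v<t$. This follows by induction on $t$, since conditioning a uniform element of a coset on the image of a known vector gives a uniform element of a coset of the stabilizer. The constraints prescribe $s_t(U)$ on one subspace, whose image is $\mathcal E_t$. Consequently
\begin{equation}\label{eq:regress}
\phi_t=\sum_{v\in J_t}\Theta_{vt}\phi_v+\psi_t,
\end{equation}
where $\psi_t$ is conditionally uniform on a sphere of radius at most $1$ centered at the origin of $\mathcal E_t^\perp$. That space has real dimension at least $n$. Put $\Theta_{vt}=0$ for $v\notin J_t$.

\emph{Step 2: the noise.} Define a strictly upper triangular matrix $\Xi$ by
\[
\Xi_{vt}=\langle\phi_v,\psi_t\rangle\,\mathbf 1\{\|\Delta^{[t-1]}\|\le\beta\}\qquad(v<t).
\]
For unit vectors $\alpha,\alpha'$ we have $\langle\alpha,\Xi\alpha'\rangle=\sum_t\alpha_t'\langle y_t,\psi_t\rangle$, where
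\[
y_t=\mathbf 1\{\|\Delta^{[t-1]}\|\le\beta\}\sum_{v<t}\alpha_v\phi_v .
\]
The vector $y_t$ is determined by $\phi_0,\dots,\phi_{t-1}$, and $\|y_t\|^2\le1+2\beta\le2$. Successive conditioning gives $\E\exp(u\,\mathrm{Re}\langle\alpha,\Xi\alpha'\rangle)\le e^{u^2/n}$ for real $u$. So $\prob(\mathrm{Re}\langle\alpha,\Xi\alpha'\rangle\ge\eta/2)\le e^{-n\eta^2/16}$, and a union bound over the net yields
\[
\prob(\|\Xi\|>\eta)\le9^{4(L+1)}e^{-n\eta^2/16}.
\]

\emph{Step 3: transport along repeated subwords.} Let $\cM$ be the map that keeps the entries $(v,t)$ with $v\in J_t$. It is $\cU$ composed with a sum of two masks, so $\|\cM\|\le2\tau$. Define
\[
(\cT_1X)_{vt}=\mathbf 1\{s_v=s_t\}X_{v-1,t-1},\qquad(\cT_2X)_{vt}=\mathbf 1\{s_{v+1}=s_t^{-1}\}X_{v+1,t-1},
\]
and $\cT=\cT_1+\cT_2$. Each $\cT_i$ is a shift followed by a mask, hence a contraction. Since $g$ is reduced, $\cT_1\cT_2=\cT_2\cT_1=0$. So $\cT^j=\cT_1^j+\cT_2^j$ has norm at most $2$ for every $j\ge1$.

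Unitarity of $s_t(U)$ gives $\langle\phi_v,\phi_t\rangle=\langle\phi_{v-1},\phi_{t-1}\rangle$ if $s_v=s_t$, and $\langle\phi_v,\phi_t\rangle=\langle\phi_{v+1},\phi_{t-1}\rangle$ if $s_{v+1}=s_t^{-1}$. In the second case, $v<t$ forces $v+1<t-1$ because $g$ is reduced. Therefore
\begin{equation}\label{eq:transport}
\cM\Delta=\cT\Delta .
\end{equation}

Let $G=\Delta-\cM\Delta$. Iterating \eqref{eq:transport} gives $\Delta=\sum_{j<D}\cT^jG+\cT^D\Delta$. It also shows, by induction on the column, that every nonzero entry of $\Delta$ equals an entry of $G$, and so has modulus at most $\|G\|$.

If $(\cT^D\Delta)_{vt}\ne0$, then $s_t\cdots s_{t-D+1}$ equals either $s_v\cdots s_{v-D+1}$ or $(s_{v+D}\cdots s_{v+1})^{-1}$. As $g$ is $D$-scattered, each row and each column of $\cT^D\Delta$ has at most $2D^2$ nonzero entries. By the Schur test, $\|\cT^D\Delta\|\le2D^2\|G\|$. Altogether,
\begin{equation}\label{eq:DeltaG}
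\|\Delta\|\le(2D+2D^2)\|G\|\le4D^2\|G\|.
\end{equation}

\emph{Step 4: induction.} Assume $\|\Xi\|\le\eta$. We have $\Delta^{[0]}=0$. Suppose that $\|\Delta^{[T-1]}\|\le\beta$, and restrict all matrices to the indices at most $T$. Step 3 remains valid, since $g_T$ is $D$-scattered.

Let $H$ be $\Delta^{[T-1]}+(\Delta^{[T-1]})^*$, padded with zeros, so that $\|H\|\le2\beta$. Taking the inner product of \eqref{eq:regress} with $\phi_v$, for $v<t\le T$, gives
\[
\Delta=\Xi+\Theta+\cU(H\Theta).
\]
We have $\cM\Theta=\Theta$, and $\cM\Xi=0$ because $\psi_t\perp\mathcal E_t$. Hence
\[
\Theta=\cT\Delta-\cM(H\Theta),\qquad G=\Xi+(\cU-\cM)(H\Theta).
\]
The matrix $\cT\Delta$ involves only $\Delta^{[T-1]}$, so its norm is at most $2\beta$. The first identity thus gives $\|\Theta\|\le2\beta+4\tau\beta\|\Theta\|$, whence $\|\Theta\|\le4\beta$. The second then gives $\|G\|\le\eta+24\tau\beta^2$. By \eqref{eq:DeltaG},
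\[
\|\Delta^{[T]}\|\le4D^2\eta+96D^2\tau\beta^2=\beta .
\]
This completes the induction.
\end{proof}

What we need is the analogous statement for the vectors $g_t(U)^{-1}\phi$. These do not form a trajectory, but a symmetry reduces them to one.

\begin{cor}\label{cor:gram}
Let $\phi$ be a uniformly random unit vector independent of $U$, and let $\Gamma'$ be the Gram matrix of the vectors $\chi_t=g_t(U)^{-1}\phi$, $0\le t\le L$. Then
\[
\prob\big(\|\Gamma'-1\|>4\beta\big)\le9^{6(L+1)}e^{-n\eta^2/16}.
\]
\end{cor}

\begin{proof}
Fix $\alpha\in\mathcal N$ and let $Y=\sum_t\bar\alpha_tg_t(U)$. Then $\langle\alpha,\Gamma'\alpha\rangle=\|Y^*\phi\|^2$ and $\langle\bar\alpha,\Gamma\bar\alpha\rangle=\|Y\phi\|^2$. For each $U$, the matrices $YY^*$ and $Y^*Y$ are unitarily conjugate. Since $\phi$ is uniform, the two random variables have the same law. So Proposition \ref{prop:gram} bounds the probability that $|\langle\alpha,(\Gamma'-1)\alpha\rangle|>2\beta$. Now take a union bound over $\mathcal N$.
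\end{proof}

\section{Proof of Theorem \ref{thm:height}}\label{sec:proofheight}

We first show that large height is detected by derivatives in directions of rank one. Below, $\phi$ is uniform on the unit sphere of $\C^n$, and $P=\phi\phi^*$.

\begin{lem}\label{lem:rankone}
For $f\in\bigcup_{M'}\cH_{M'}$, $1\le j\le r$, $M>0$ and $1\le L\le n$,
\[
\|(1-\Pi_M^j)f\|\le\frac1{L!}\Big(\frac{2n}M\Big)^L\Big(\E_\phi\big\|dT^{x_j}(P)^Lf\big\|^2\Big)^{\frac12}.
\]
\end{lem}

\begin{proof}
By Schur's lemma, $\E_\phi\,d\pi_\nu(P)^{2L}$ is a nonnegative scalar $\mu_\nu$. Let $v_\nu$ be a unit highest weight vector of $\pi_\nu$, and put $F(\phi)=\langle v_\nu,d\pi_\nu(\phi\phi^*)^Lv_\nu\rangle$. Then $\E|F|^2\le\mu_\nu$. At the first and last basis vectors of $\C^n$, the function $F$ takes the values $\nu_1^L$ and $\nu_n^L$.

Now $F$ is a polynomial of bidegree $(L,L)$ in $(\phi,\bar\phi)$. Such polynomials form a $\U(n)$-invariant space of functions on the sphere, of dimension at most $\binom{n+L-1}L^2$. The reproducing kernel of this space is constant on the diagonal, where it equals the dimension. Therefore
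\[
\|\nu\|_\infty^{2L}\le\sup|F|^2\le\binom{n+L-1}L^2\E|F|^2\le\Big(\frac{(2n)^L}{L!}\Big)^2\mu_\nu .
\]
The lemma follows by decomposing $f$ into isotypic components for $T^{x_j}$.
\end{proof}

\begin{lem}\label{lem:product}
Let $\chi_0,\dots,\chi_l\in\C^n$, where $l+1\le n/2$, have Gram matrix $\Gamma'$. Let $R'\ge1$, and suppose that $R'\tau\|\Gamma'-1\|\le\frac12$, with $\tau=2\log n$. If $|\gamma_t|\le R'$ for all $t$, then the product of the matrices $1+\gamma_t\chi_t\chi_t^*$, in increasing or in decreasing order, has norm at most $1+4R'$.
\end{lem}

\begin{proof}
By symmetry we treat one order. Let $X$ be the matrix with columns $\chi_t$, so that $\|X\|^2\le2$. Given a unit vector $y$, put $y_{-1}=y$, $\omega_t=\langle\chi_t,y_{t-1}\rangle$ and $y_t=y_{t-1}+\gamma_t\omega_t\chi_t$. Then
\[
\omega_t=\langle\chi_t,y\rangle+\sum_{v<t}\Gamma'_{tv}\gamma_v\omega_v .
\]
The strictly lower triangular part of $\Gamma'$ has norm at most $\tau\|\Gamma'-1\|$. So $\|\omega\|\le\sqrt2+\frac12\|\omega\|$, that is, $\|\omega\|\le2\sqrt2$. Finally $\|y_l\|\le1+R'\|X\|\|\omega\|\le1+4R'$.
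\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Put $R=2e^{Q+2}/\delta$ and $R'=e^R+1$. Write $g=s_l\cdots s_1$, where we may assume $1\le l\le L$, and let $f=\rho(g)v$. Fix $j\le r$. For $z\in\C$, let $U^z$ be the tuple obtained from $U$ by replacing $U_j$ with $e^{\ii zP}U_j$. The function $F(z)=\pi(g(U^z))v$ is entire, and
\begin{equation}\label{eq:derivative}
\E_\phi\big\|dT^{x_j}(P)^Lf\big\|^2=\E_{U,\phi}\|F^{(L)}(0)\|^2 .
\end{equation}
The Leibniz rule and \eqref{eq:basic} show that always $\|F^{(L)}(0)\|\le(KL)^L$.

Let $\chi_t=g_t(U)^{-1}\phi$ and $\Gamma'$ be as in Corollary \ref{cor:gram}, and let $\mathcal B$ be the event that $\|\Gamma'-1\|>4\beta$. Since $D\le Q\log n$, there is $c_Q>0$, depending only on $Q$, such that
\[
\prob(\mathcal B)\le9^{6(L+1)}\exp\big(-c_Qn/(\log n)^{10}\big).
\]

We have $g(U^z)=Z_l\,s_l(U)\,Z_{l-1}\cdots Z_1\,s_1(U)\,Z_0$. Here $Z_t=e^{\ii zP}$ if $s_t=x_j$, $Z_t=e^{-\ii zP}$ if $s_{t+1}=x_j^{-1}$, and $Z_t=1$ otherwise. For $|z|\le R$, both $Z_t$ and its inverse have the form $1+\gamma P$ with $|\gamma|\le R'$. Writing $Z_t=1+\gamma_tP$, we get
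\[
g(U^z)=g(U)\,(1+\gamma_l\chi_l\chi_l^*)\cdots(1+\gamma_0\chi_0\chi_0^*).
\]
Outside $\mathcal B$ we have $R'\tau\|\Gamma'-1\|\le R'/(48D^2)$, which is at most $\frac12$ for large $n$ because $D\ge\log n$. Lemma \ref{lem:product} then gives $\|g(U^z)^{\pm1}\|\le1+4R'$ for all $|z|\le R$. By \eqref{eq:basic} and Cauchy's estimate,
\[
\|F^{(L)}(0)\|\le L!\,R^{-L}(1+4R')^K\qquad\text{outside }\mathcal B .
\]

Insert the two bounds on $F^{(L)}(0)$ into \eqref{eq:derivative}, and apply Lemma \ref{lem:rankone} with $M=\delta n$. Using $L^L\le e^LL!$, we obtain
\[
\|(1-\Pi_{\delta n}^j)f\|\le\Big(\frac2{\delta R}\Big)^L(1+4R')^K+\Big(\frac{2eK}\delta\Big)^L\prob(\mathcal B)^{\frac12}.
\]
Choose $\kappa<1$ with $\kappa\log(1+4R')\le1$ and $\kappa\le c_Q/8$. Since $K\le\kappa L$, the first term is at most $e^{-(Q+1)L}$. For large $n$, the second term is at most
\[
\exp\Big(2L\log n-\frac{c_Qn}{2(\log n)^{10}}\Big)\le\exp\Big(-\frac{c_Qn}{4(\log n)^{10}}\Big)\le e^{-(Q+1)L}.
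\]
Summing over $j$ gives $\|(1-\Pi_{\delta n})f\|\le2re^{-(Q+1)L}$, which is at most $e^{-QL}$ for large $n$.
\end{proof}

\end{document}
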